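\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\PGL}{PGL}
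\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\title[Non-vanishing of Stickelberger elements]{Non-vanishing of anticyclotomic Stickelberger elements in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F67; Secondary 11F75, 11R23, 37A44}

\begin{document}

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields and $\pi$ a cuspidal automorphic representation of $\PGL_2$ over $F$ with cuspidal base change to $E$.
We prove that the central value of the base change is non-zero for infinitely many twists by ring class characters of finite order, unless root numbers forbid it.
The signature of $E/F$ is arbitrary.
It follows that the anticyclotomic Stickelberger elements of Bergunde and Gehrmann do not all vanish, and that the toric cycles of a single quadratic extension detect the cuspidal cohomology of quaternionic Shimura varieties.
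If the number of split Archimedean places is at most a small absolute constant times $[F:\Q]$, we find the characters in the anticyclotomic $p$-tower for every prime $p$.
This carries the theorem of Cornut and Vatsal on central values beyond CM extensions.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Consider an elliptic curve $A/\Q$ and an imaginary quadratic field $E$.
In \cite{Ma} Mazur predicts that, for almost all characters $\chi$ of the anticyclotomic $\Z_p$-extension of $E$, the function $L(A/E,\chi,s)$ vanishes at $s=1$ only as much as its functional equation demands.
If the sign is $+1$ and $p$ is ordinary, this says that the $p$-adic $L$-function of Bertolini and Darmon (cf.~\cite{BD}) is non-zero.
Vatsal proves this in \cite{Va} by means of Ratner's theorems.
Cornut and Vatsal extend the result to CM extensions of totally real fields in \cite{CV}.

In \cite{BG} Bergunde and Gehrmann attach Stickelberger elements to a Hilbert modular form and an \emph{arbitrary} quadratic extension $E$ of the base field.
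They give a lower bound for the order of vanishing and express the leading term by $p$-adic periods and the untwisted central value.
If that value is zero and $E$ is not a CM field, their results leave open whether all of these elements vanish.
We show that they do not, and we prove the analogue of the theorem of Cornut and Vatsal for a class of extensions that are not CM.

Let $F$ be any number field, $E/F$ a quadratic extension and $T=E^\ast/F^\ast$.
Write $d$ for the number of Archimedean places of $F$ that split in $E$, so that $d=0$ is the CM case.
Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A)$ whose base change $\pi_E$ is cuspidal, and let $\chi_0$ be a unitary character of $[T]=T(F)\backslash T(\A)$.
Our first result (Theorem \ref{horizontal}) is the following: if the root number of $\pi_E\otimes\chi_0$ is $+1$, then
$$L(1/2,\pi_E\otimes\chi_0\chi)\neq 0\quad\text{for infinitely many characters $\chi$ of $[T]$ of finite order.}$$
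This is the anticyclotomic counterpart of Rohrlich's theorem \cite{Ro}.
To find such characters among the genus characters one would need simultaneous non-vanishing of two quadratic twists.
For elliptic curves over $\Q$ this follows from Goldfeld's conjecture, of which a proof has been announced; see \cite{Di}.

Our second result (Theorem \ref{vertical}) concerns the Galois group $\Gamma\cong\Z_p^\rho$ of the compositum of all anticyclotomic $\Z_p$-extensions of $E$.
There is an absolute constant $\epsilon_0>0$ with the following property: if
$$d\leq \epsilon_0\,[F:\Q]$$
and the generic root number in the tower is $+1$, then $L(1/2,\pi_E\otimes\chi_0\chi)\neq0$ for infinitely many characters $\chi$ of $\Gamma$.
There is no condition on $p$.
For example, this covers all extensions with exactly one split real place of totally real fields of sufficiently large degree.
The constant $\epsilon_0$ is effectively computable but very small.
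One expects $d<[F:\Q]$ to suffice, and we do not prove this.
Neither do we treat derivatives in the case of root number $-1$.

In Section \ref{Applications} we return to Hilbert modular forms of parallel weight $2$.
We show that the Hecke translates of one toric cycle detect all cuspidal classes in the middle cohomology of a quaternionic Shimura variety (Theorem \ref{cycles}).
We also deduce the non-vanishing of Stickelberger elements and of the $p$-adic $L$-functions built from them (Corollary \ref{padic}).

The difficulty in the case $d>0$ comes from the relative units of $E/F$, which form a group of rank $d$.
They turn CM points into compact tori of growing volume, and equidistribution only says that the mean value of a cusp form on these tori tends to zero.
In terms of characters, those of finite order make up a proportion of roughly $1/R$ of all characters of conductor $\fc$ and bounded infinity type, where $R$ is the order of the unit group modulo $\fc$.
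To isolate them one has to evaluate the correlation
$$I_\fc(u)=\int_{[T]}\phi(tua_\fc)\overline{\phi(ta_\fc)}\,dt$$
for every shift $u\in T(\A)$ with an error smaller than $1/R$.
Here $\phi$ is a cusp form on a quaternion algebra and $[T]a_\fc$ is the toric orbit of conductor $\fc$.

This is a quantitative form of the mixing conjecture of Michel and Venkatesh (cf.~\cite{MV}).
Over $\Q$ there are results without a rate in \cite{Kh} and with logarithmic rates in \cite{BBK} and \cite{BM}; see also the recent preprint \cite{RC}.
For unipotent flows on quotients of $\SL_2(\R)\times\SL_2(\R)$ a polynomial rate is due to Lindenstrauss, Mohammadi and Wang (cf.~\cite{LMW}).
For conductors without large prime factors we obtain a power saving whose exponent \emph{does not depend on $F$} (Theorem \ref{mixing}).
This uniformity is what makes the result on towers possible.

The only deep input to the mixing theorem is the spectral gap.
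We first show that the Hecke orbits of two nearby points are almost uncorrelated.
An induction on the conductor then shows that a given Hecke orbit is correlated with very few others.
This step is a quantitative relative of Ratner's proof in \cite{Ra} that joinings of horocycle flows have finite fibres.
A closing argument in the spirit of \cite{EiMV} finally shows that a shift with large correlation is close to a rational point of small height.
As in \cite{ElMV}, such shifts are handled by equidistribution on a Hecke correspondence.
The use of conductors modulo which there are few units is taken from \cite{Ro}; we construct them by a sieve argument of Erd\H{o}s (cf.~\cite{Er}).

\bigskip
\textbf{Notations}.
The ring of adeles of $F$ is $\A$, and $\A^S$ is its factor away from a set of places $S$.
For an algebraic group $G/F$ we put $G_v=G(F_v)$ and decompose $G(\A)=G_S\times G(\A^S)$.
The quotients $[G]=G(F)\backslash G(\A)$ that occur carry their invariant probability measures.
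Integrals over compact subgroups of $G_S$ are mean values.
The norm of an ideal $\fc\subseteq\OO_F$ is $|\fc|$, and we write $q=|\p|$ when the prime $\p$ is clear from the context.
We call $\fc$ \emph{$\delta$-smooth} if $|\p|\leq|\fc|^\delta$ for all $\p\mid\fc$.
Absolute values are normalized by the Haar modulus.
The height of $z\in E$ is $H_E(z)=\prod_w\max(1,|z|_w)$, where $w$ runs over the places of $E$.

The quadratic character of $E/F$ is denoted by $\eta$.
We fix a cuspidal automorphic representation $\pi$ of $\PGL_2(\A)$ with $\pi\not\cong\pi\otimes\eta$.

Constants implied by $\ll$, by $O(\cdot)$ and by the word ``large'' may depend on all fixed data, including $F$ and small positive parameters.
Constants implied by $O(\cdot)$ \emph{in an exponent} are absolute.

\section{Heights and Hecke orbits}
This section fixes coordinates adapted to the torus and records the consequences of reduction theory and of the spectral gap that we need.

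Let $B/F$ be a quaternion algebra containing $E$, possibly split, to which $\pi$ has a Jacquet-Langlands transfer $\pi_B$.
Put $G=B^\ast/F^\ast$ and choose a maximal order $\mathcal{R}\supseteq\OO_E$ of $B$.

\subsection{Heights}
Let $\p$ be a prime at which $B$ is split and $\varpi$ a uniformizer.
We identify $\mathcal{R}_\p$ with the ring of $\OO_{F,\p}$-linear endomorphisms of $\OO_{E,\p}$, on which $E$ acts by multiplication.
A basis of $\OO_{E,\p}$ whose second vector is $1$ gives $G_\p=\PGL_2(F_\p)$.
For $j\geq0$ let $K_\p(j)$ be the principal congruence subgroup of level $\p^j$.
The group $U_\p^{(j)}=T_\p\cap K_\p(j)$ is the image of $(\OO_{F,\p}+\p^j\OO_{E,\p})^\ast$.
For an ideal $\fc=\prod\p^{n_\p}$ composed of such primes we set $a_\fc=(\diag(\varpi^{n_\p},1))_\p$.
We write $g\equiv1\bmod\fc$ if $g_\p\in K_\p(n_\p)$ for all $\p\mid\fc$.

At every other place let $K_v(0)$ be a maximal compact subgroup of $G_v$ containing the one of $T_v$.
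If $B$ is non-split at $v$, put $H_v=1$.
Otherwise choose coordinates in which $K_v(0)$ is the standard maximal compact subgroup, and put
$$H_v(g)=|z|_v\quad\text{for } g\in K_v(0)\diag(z,1)K_v(0),\ |z|_v\geq1.$$
The height $H=\prod_vH_v$ satisfies $H(gg')\leq H(g)H(g')$ and $H(g^{-1})=H(g)$.
At a prime, $\log_qH_\p(g)$ is the distance by which $g$ moves the base vertex of the Bruhat-Tits tree.
In particular, $g^{-1}K_\p(j+r)g\subseteq K_\p(j)$ if $H_\p(g)\leq q^r$.
Since $H^{-3}$ is integrable, we have
\begin{align}\label{count}
\vol\{g\mid H(g)\leq X\}\ll X^3\quad\text{and}\quad\#\{\gamma\in G(F)\mid H(\gamma)\leq X\}\ll X^3.
\end{align}
The first bound holds uniformly on all partial products of the $G_v$.

We also need a height adapted to $\fc$.
Let $\fc_g$ be the largest divisor of $\fc$ with $g\equiv1\bmod\fc_g$, and define
$$H_\fc(g)=|\fc/\fc_g|^2H(g).$$
Looking at the tree one sees that $H(a_\fc^{-1}ga_\fc)\leq H_\fc(g)$.
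For a lower bound let $n=\ord_\p\fc$, take $k\in K_\p(0)$ with primitive second column $\xi$, and represent $g_\p$ by a primitive integral matrix.
The upper right entry of $a_\fc^{-1}k^{-1}gka_\fc$ is a unit times $\varpi^{-n}\det(g\xi,\xi)$.
Hence
\begin{align}\label{entry}
H_\p(a_\fc^{-1}k^{-1}gka_\fc)\geq q^{2n}\,|\det(g\xi,\xi)|_\p^2\,H_\p(g).
\end{align}
The quadratic form $\det(g\xi,\xi)$ is divisible by $\p^j$ if and only if $g$ is scalar modulo $\p^j$.
For $g\in T_\p$ this can be tested on the vector $\xi=1\in\OO_{E,\p}$, so that
\begin{align}\label{torusheight}
H(a_\fc^{-1}ua_\fc)=H_\fc(u)\quad\text{for all } u\in T(\A).
\end{align}

The map $\lambda(t)=t/\bar t$ identifies $T$ with the torus of elements of norm one.

\begin{Lemma}\label{torus}
\begin{enumerate}[(i)]
\item For $t\in T(F)$ we have $H(t)\asymp H_E(\lambda(t))$. If $t\neq1$ and $t\equiv1\bmod\fc$, then $H(t)\gg|\fc|^2$.
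\item If $j\geq1$ and $t\in T_\p$ satisfies $\lambda(t)\equiv1\bmod2\p^j$, then $t\in U_\p^{(j)}$.
\item If $j\geq1$ or $\p$ is inert, then $U_\p^{(j)}$ acts transitively on $K_\p(j)a_{\p^n}K_\p(j)/K_\p(j)$ for all $n\geq0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The local factors of the two heights in (i) are comparable at all places and equal at almost all.
If $t\equiv1\bmod\fc$, then $\fc\OO_E$ divides the numerator of $\lambda(t)-1$, and the second claim follows from the product formula.
In (ii) the element $t$ is represented by $(1+\lambda(t))/2$.

For (iii) let $k$ be an invertible integral matrix congruent to $1$ modulo $\p^j$.
The image $u$ of the vector $1$ under $k$ is a unit congruent to $1$ modulo $\p^j$.
The matrix $u^{-1}k$ is lower triangular, so it fixes the coset $a_{\p^n}K_\p(j)$.
\end{proof}

\subsection{Moduli}
We fix a set $S$ of primes at which $B$ is split, an integer $s$ and a class of ideals called \emph{moduli}.
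There is a vertical and a horizontal case:
\begin{itemize}
\item[(V)] $S$ is finite, $s\geq1$, and the moduli are all ideals supported on $S$.
\item[(H)] $S$ consists of inert primes of sufficiently large norm, $s=0$, and the moduli are the squarefree ideals supported on $S$.
\end{itemize}
For a modulus $\fc$ put $K(\fc)=\prod_{\p\in S}K_\p(s+\ord_\p\fc)$, and let $K=K(\OO_F)$.
We give $K$ volume one in $G_S$, so that $\vol K(\fc)\asymp|\fc|^{-3}$.
For $x\in[G]$ let $\hgt(x)$ be the least height of a representative of $x$.

\begin{Lemma}\label{reduction}
\begin{enumerate}[(i)]
\item Every $x\in[G]$ has a representative $x_1k$ with $x_1\in G(\A^S)$, $k\in K$ and $H(x_1)\ll\hgt(x)$.
Every element of $[T]$ has such a representative with $x_1,k\in T(\A)$ and $H(x_1)\ll1$.
\item For every $\varepsilon>0$ and every modulus $\fb$ we have
$$\int_K\hgt(xka_\fb)\,dk\ll|\fb|^{\varepsilon}\hgt(x)^2.$$
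\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose first that $G=\PGL_2$, with Borel subgroup $P$.
Put $f(g)=|\det g|/\|(0,1)g\|^2$, where the local norms are adapted to the groups $K_v(0)$.
Then $f(gg')\leq f(g)H(g')$, and $f$ is bounded on $G(F)$.
By reduction theory $x$ has a representative $g$ with $H(g)\ll f(g)$ whose finite component lies in a fixed compact set.
It follows that $H(g)\asymp f(g)\asymp\hgt(x)$.
Thus $\hgt(x)\ll\mathrm{E}(x)\ll\hgt(x)^{1+\varepsilon}$ for the Eisenstein series
$$\mathrm{E}(x)=\sum_{\gamma\in P(F)\backslash G(F)}f(\gamma x)^{1+\varepsilon}.$$
The mean of $f(gka_\fb)$ over $k\in\prod_{\p\in S}K_\p(0)$ is $f(g)$, and $f(gka_\fb)\leq|\fb|f(g)$.
This gives $\int_K\mathrm{E}(xka_\fb)\,dk\ll|\fb|^\varepsilon\mathrm{E}(x)$ and hence (ii).
If $B$ is non-split, then $[G]$ is compact and (ii) is trivial.

In all cases we have representatives of height $\ll\hgt(x)$ whose finite components lie in a compact set independent of $S$.
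In case (H) their $S$-components lie in $K$.
In case (V) they lie in finitely many cosets of $K$, each of which meets $G(F)$ by weak approximation.
This proves (i) for $G$.
The same argument applies to the compact group $[T]$.
\end{proof}

\subsection{Equidistribution}
Let $L^2_0\subseteq L^2([G])$ be the orthogonal complement of the characters.
For $g\in G(\A)$ and $f_1,f_2\in L_0^2$ let $d_i$ be the dimension of the space spanned by $f_i$ under $\prod_{v:\,g_v\neq1}K_v(0)$.
The bound of Gelbart and Jacquet \cite{GJ} towards the Ramanujan conjecture together with \cite{CHH} gives
\begin{align}\label{gap}
|\langle gf_1,f_2\rangle|\ll(d_1d_2)^{1/2}H(g)^{-1/5}\|f_1\|\,\|f_2\|;
\end{align}
see also Section 9.1 of \cite{Ve}.

Until the end of Section \ref{Correlations} we fix a $K$-invariant vector $\phi\in\pi_B$ that is finite under $\prod_vK_v(0)$.
It is bounded, and so are its derivatives.
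We regard quadratic idele class characters of $F$ as characters of $[G]$ through the reduced norm.
Let $\mathcal{X}$ be the finite set of such characters $\mu$ with $\pi\otimes\mu\cong\pi$.

\begin{Lemma}\label{equi}
Let $x\in[G]$ and $g\in G(\A)$, and let $K'\subseteq K$ be an open subgroup fixing $g\phi$.
Put $Y=\hgt(x)H(g)[K:K']$.
For every modulus $\fc$ we have
$$\int_{K'}\phi(xka_\fc g)\overline{\phi(xka_\fc)}\,dk=\sum_{\mu\in\mathcal{X}}\mu(xa_\fc)\langle g\phi,\mu\phi\rangle+O\bigl(Y^{O(1)}|\fc|^{-1/5}\bigr).$$
\end{Lemma}

\begin{proof}
Let $f$ be the projection of $g\phi\cdot\overline\phi$ to $L_0^2$.
The difference between the integral and the sum is $f_\fc(x)=\int_{K'}f(xka_\fc)\,dk$.
Let $D=\prod_{v\mid\infty}D_v$, where $D_v$ is a monomial of degree at most $4$ in a basis of the Lie algebra of $G_v$.
Then $\|Df\|\ll H(g)^4$, and \eqref{gap} gives
$$\|Df_\fc\|\ll[K:K']H(g)^4|\fc|^{-1/5}.$$
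The function $f_\fc$ is invariant under an open subgroup $U\subseteq\prod_\p K_\p(0)$ of index $\ll[K:K']H(g)^3$.
We apply the Sobolev inequality to one Archimedean place at a time, each group $G_v$ having dimension at most $6$.
For a fixed compact neighbourhood $\Omega$ of $1$ in $G_\infty$ we get
$$|f_\fc(x)|^2\ll\vol(U)^{-1}\sum_D\int_{\Omega U}|Df_\fc(xu)|^2\,du.$$
By \eqref{count} the fibres of the map $\Omega U\to[G]$, $u\mapsto xu$, have $\ll\hgt(x)^6$ elements.
The claim follows.
\end{proof}

\section{Correlations of Hecke orbits}\label{Correlations}
The aim of this section is the mixing theorem.
We deduce it from a study of the function
$$\Psi_\fc(x,y)=\int_K\phi(xka_\fc)\overline{\phi(yka_\fc)}\,dk$$
on $[G]\times[G]$, which is an inner product of two bounded functions in $L^2(K)$.
It is right invariant under $K(\fc)\times K(\fc)$ and under the diagonal action of $K$.
If $\fc=\fa\fb$, then
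\begin{align}\label{recursion}
\Psi_\fc(x,y)=\int_K\Psi_\fa(xka_\fb,yka_\fb)\,dk,
\end{align}
because $Ka_\fb Ka_\fa K=Ka_\fc K$.
In case (V) this equality follows from the Iwahori factorization of $K$, and in case (H) the ideals $\fa$ and $\fb$ are coprime.

\subsection{Nearby points}

\begin{Lemma}\label{nearby}
There is an absolute constant $0<\beta<1$ such that
$$\Psi_\fc(xg,x)\ll H_\fc(g)^{-1/6}$$
for all $x\in[G]$ and $g\in G_S$ with $\hgt(x)\leq|\fc|^\beta$ and $H_\fc(g)\leq|\fc|^\beta$.
\end{Lemma}

\begin{proof}
Put $X=H_\fc(g)$ and $g_k=a_\fc^{-1}k^{-1}gka_\fc$.
Then $H(g_k)\leq X$ and
$$\Psi_\fc(xg,x)=\int_K\phi(xka_\fc g_k)\overline{\phi(xka_\fc)}\,dk.$$
For $\p\in S$ let $n=\ord_\p\fc$ and $j=\ord_\p\fc_g$, and let $q^r=q^{2(n-j)}H_\p(g)$ be the local factor of $X$.
The group $K'=\prod_\p K_\p(s+r)$ has index at most $X^3$ in $K$ and fixes all the vectors $g_k\phi$.

We claim that $g_k\phi$ only depends on $kK'$.
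It suffices to see that the commutator of $k^{-1}gk$ with an element of $K'$ lies in $K(\fc)$.
If $g_\p\in K_\p(0)$, its $\p$-component lies in $K_\p(j+s+r)$.
Otherwise it lies in $K_\p(s+2n)$.
Both groups are contained in $K_\p(s+n)$, which proves the claim.
We apply Lemma \ref{equi} to each coset of $K'$ and bound its main term by \eqref{gap}.
For small $\beta$ this gives
$$\Psi_\fc(xg,x)\ll\int_KH(g_k)^{-1/5}\,dk+|\fc|^{-1/6}.$$

We enlarge $K$ to $\prod_\p K_\p(0)$ and factor the integral.
A prime with $j=n$ contributes $q^{-r/5}$.
If $j<n$, then \eqref{entry} shows that $H_\p(g_k)\geq q^r|Q(\xi)|_\p^2$ for a primitive binary quadratic form $Q$.
Over an extension of $F_\p$ the form $Q$ is a product of two primitive linear forms.
Therefore the set of $\xi$ with $|Q(\xi)|_\p\leq q^{-m}$ is contained in two discs of radius $q^{-m/2}$ in $\mathbb{P}^1(F_\p)$, and it has measure at most $2q^{-m/2}$.
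So the prime contributes at most
$$q^{-r/5}\sum_{m\geq0}2q^{-m/2+2m/5}\leq30\,q^{-r/5}.$$
The product of the primes with $j<n$ has norm at most $X$.
Hence the product of the constants $30$ is $\ll X^{1/30}$.
\end{proof}

\subsection{Exceptional classes}
For $y\in[G]$ and $Y\geq1$ we define
\begin{align*}
\BB_\fc(y,Y)&=\{x\in[G]\mid\hgt(x)\leq Y,\ |\Psi_\fc(x,y)|\geq1/Y\},\\
V_\fc(Y)&=|\fc|^3\sup_y\vol\BB_\fc(y,Y).
\end{align*}
The set $\BB_\fc(y,Y)$ is a union of $K(\fc)$-orbits, and one should think of $V_\fc(Y)$ as their number.

\begin{Lemma}\label{descent}
Fix $\delta>0$. Let $\fc=\fa\fb$, and let $Y\geq|\fb|^\delta$ be large.
\begin{enumerate}[(i)]
\item If $|\Psi_\fc(x,y)|\geq1/Y$, the set of $k\in K$ with $|\Psi_\fa(xka_\fb,yka_\fb)|\geq1/(2Y)$ has measure $\gg1/Y$.
If $\hgt(x)\leq Y$, the set of $k\in K$ with $\hgt(xka_\fb)>Y^5$ has measure $\ll1/Y^2$.
\item If $|\fb|^6\leq|\fc|^\beta$ and $Y\leq|\fc|^\beta$, then $V_\fc(Y)\ll Y^{63}\,V_\fa(Y^5)$.
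\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) follows from \eqref{recursion}, the boundedness of $\Psi_\fa$ and Lemma \ref{reduction} (ii).

For (ii) fix $y$ and write $\BB=\BB_\fc(y,Y)$.
By (i) and Fubini's theorem there exists $b\in Ka_\fb$ such that
$$\vol\BB\ll Y\vol(\BB\cap\BB'),\quad\text{where }\BB'=\BB_\fa(yb,Y^5)\,b^{-1}.$$
The set $\BB'$ has volume at most $|\fa|^{-3}V_\fa(Y^5)$.
It is right invariant under the compact group $L=bK(\fa)b^{-1}$, which has volume $\asymp|\fa|^{-3}$.
Thus it suffices to show that for every $x\in[G]$ the set $A=\{g\in L\mid xg\in\BB\}$ satisfies
\begin{align}\label{density}
\vol A\ll Y^{62}|\fc|^{-3}.
\end{align}
Indeed, averaging over $L$ then gives $\vol(\BB\cap\BB')\ll Y^{62}|\fb|^{-3}\vol\BB'$.

For $g\in L$ we have $H(g)\leq|\fb|^2$, and $\fc/\fc_g$ divides $\fb^2$.
So $H_\fc\leq|\fb|^6$ on $L$, and Lemma \ref{nearby} applies to any two points of $xA$.
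By the Cauchy-Schwarz inequality in $L^2(K)$ we get
\begin{align*}
\frac{(\vol A)^2}{Y^2}\leq\Bigl(\int_A|\Psi_\fc(xg,y)|\,dg\Bigr)^2
&\ll\int_A\int_A|\Psi_\fc(xg,xg')|\,dg\,dg'\\
&\ll\int_A\int_AH_\fc(g'^{-1}g)^{-1/6}\,dg\,dg'.
\end{align*}
If $H_\fc(g)\leq X$, then $\fe=\fc/\fc_g$ is one of $O(X^{1/2})$ ideals of norm at most $X^{1/2}$.
By \eqref{count} each of them accounts for a subset of $G_S$ of volume $\ll X^3|\fc/\fe|^{-3}$.
So $\{g\in G_S\mid H_\fc(g)\leq X\}$ has volume $\ll X^5|\fc|^{-3}$, and
$$Y^{-2}\vol A\ll X^5|\fc|^{-3}+X^{-1/6}\vol A.$$
Taking for $X$ a large constant multiple of $Y^{12}$ we obtain \eqref{density}.
\end{proof}

\begin{Def}
The set $\EE_\fc(Y)$ of \emph{exceptional classes} consists of those $h\in K/K(\fc)$ for which there are $x,y\in G(\A^S)$ with $H(x),H(y)\leq Y$ and $|\Psi_\fc(xh,y)|\geq1/Y$.
\end{Def}

\begin{Proposition}\label{few}
For every $\alpha>0$ there is $\delta>0$, depending only on $\alpha$, such that $\#\EE_\fc(|\fc|^\delta)\leq|\fc|^\alpha$ for all $\delta$-smooth moduli $\fc$ of large norm.
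\end{Proposition}

\begin{proof}
Put $Y=|\fc|^\delta$.
There exists $f\in C_c(G(\A^S))$ with $\phi=\int f(g)\,g\phi\,dg$.
Hence
$$\Psi_\fc(xh,y)=\iint f(g)\overline{f(g')}\,\Psi_\fc(xgh,yg')\,dg\,dg'.$$
If $h$ is exceptional, it follows that the pairs $(x',y')\in G(\A^S)^2$ with $H(x'),H(y')\leq Y^2$ and $|\Psi_\fc(x'h,y')|\geq Y^{-2}$ form a set of measure $\gg1/Y$.
For fixed $y'$ the points $x'h$ map to $\BB_\fc(y',Y^2)$.
By \eqref{count} this map has fibres of size $\ll Y^{12}$, and $y'$ ranges over a set of measure $\ll Y^6$.
Integrating over $h\in K$ we find
\begin{align}\label{EV}
\#\EE_\fc(Y)\ll Y^{19}\,V_\fc(Y^2).
\end{align}

Let $\theta=\alpha/4$ and assume $\delta\leq\theta\beta/12$.
As long as the remaining modulus has norm greater than $|\fc|^\theta$, we split off a factor $\fb$ with
$$|\fc|^{\theta\beta/12}\leq|\fb|\leq|\fc|^{\theta\beta/6}.$$
This is possible because $\fc$ is $\delta$-smooth, and it ends after at most $\nu=\lceil12/(\theta\beta)\rceil$ steps.
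If $2\cdot5^\nu\delta\leq\theta\beta$, then Lemma \ref{descent} (ii) applies at every step.
For the last modulus $\fa$ we use the trivial bound $V_\fa\leq|\fa|^3\leq|\fc|^{3\theta}$.
The result is $V_\fc(Y^2)\ll Y^{63\cdot5^\nu}|\fc|^{3\theta}$.
Together with \eqref{EV} this proves the claim for small $\delta$.
\end{proof}

\subsection{A closing argument}
Next we show that the exceptional classes in the torus are almost rational.

\begin{Proposition}\label{closing}
For every $\alpha>0$ there is $\delta>0$, depending only on $\alpha$, with the following property.
If $\fc$ is a $\delta$-smooth modulus of large norm and the class of $h\in K\cap T_S$ lies in $\EE_\fc(|\fc|^\delta)$, then $H_\fc(th)\leq|\fc|^\alpha$ for some $t\in T(F)$.
\end{Proposition}

\begin{proof}
It suffices to prove the bound $|\fc|^{O(\alpha)}$ for all sufficiently small $\alpha$.
Let $\delta$ be small in terms of $\alpha$, put $Y=|\fc|^\delta$, and choose $x,y$ as in the definition of $\EE_\fc(Y)$.
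Write $\fc=\fa\fb$ with $|\fc|^\alpha\leq|\fb|\leq|\fc|^{2\alpha}$.

By Lemma \ref{descent} (i) and Lemma \ref{reduction} (i) there is a set of $k\in K$ of measure $\gg1/Y$ for which $|\Psi_\fa(xhka_\fb,yka_\fb)|\geq1/(2Y)$ and
$$yka_\fb=\gamma y_1\kappa,\qquad xhka_\fb=\gamma'x_1\kappa'$$
with $\gamma,\gamma'\in G(F)$, $\kappa,\kappa'\in K$, and $x_1,y_1\in G(\A^S)$ of height at most $Y^6$.
The components of $\gamma$ and $\gamma'$ in $G_S$ lie in $Ka_\fb K$.
Their components in $G(\A^S)$ have height at most $Y^7$.
In $G_S$ we have $\gamma'^{-1}h\gamma=\kappa'\kappa^{-1}$, and the class of this element lies in $\EE_\fa(Y^6)$.

The coset $\gamma K=ka_\fb K$ takes $\gg|\fb|/Y$ values.
On the other hand, $\#\EE_\fa(Y^6)\leq|\fc|^{\alpha/3}$ by Proposition \ref{few}.
So there are at least $|\fc|^{\alpha/2}$ pairs $(\gamma,\gamma')$ with distinct $\gamma$ for which $\gamma'^{-1}h\gamma$ lies in one and the same coset of $K(\fa)$.

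Few of these $\gamma$ lie in the coset $T(F)\gamma_0$ of one of them.
Indeed, for $\p\in S$ the class of $\gamma\gamma_0^{-1}$ in $T_\p/U_\p^{(0)}$ takes at most $4\ord_\p\fb+1$ values.
Two elements with the same classes have a quotient of height at most $Y^{28}$.
By \eqref{count} the coset therefore contains $\ll Y^{85}$ of them.
Since $T(F)$ has index two in its normalizer, we find two pairs such that $\tau=\gamma_1\gamma_2^{-1}$ does not normalize $E$.
Put $\tau'=\gamma_1'\gamma_2'^{-1}$.
Then $H(\tau),H(\tau')\leq|\fc|^{5\alpha}$, and in $G_S$ we have
\begin{align}\label{conj}
h\tau h^{-1}\in\tau'\cdot(h\gamma_2)K(\fa)(h\gamma_2)^{-1}.
\end{align}

Write $B=E\oplus EJ$ with $Jz=\bar zJ$ for $z\in E$ and $\mathcal{R}\subseteq E\oplus\OO_EJ$.
Fix a non-zero $\iota\in\OO_E$ of trace zero, and let $r(g)$ be the coefficient of $J$ in $g\iota g^{-1}$.
We have
$$r(\tau)\neq0,\qquad r(h\tau h^{-1})=\lambda(h)r(\tau),\qquad H_E(r(\gamma))\ll H(\gamma)^2\ \text{ for }\gamma\in G(F).$$
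Let $n=\ord_\p\fc$ and $m=\ord_\p\fb$, and suppose that $n>4m$.
The group on the right of \eqref{conj} has $\p$-component in $K_\p(n-2m)$, and conjugation by $\tau'$ maps $\mathcal{R}_\p$ into $\p^{-2m}\mathcal{R}_\p$.
Hence
$$\lambda(h)r(\tau)-r(\tau')\in\p^{n-4m}\OO_{E,\p}.$$
Consider $z=r(\tau')/r(\tau)\in E$.
Its height is at most $|\fc|^{O(\alpha)}$, and so is the norm of the numerator of $r(\tau)$.
Thus $z\equiv\lambda(h)$ modulo a divisor $\fc'$ of $\fc$ with $|\fc/\fc'|\leq|\fc|^{O(\alpha)}$.
In particular, $z\bar z\equiv1\bmod\fc'$.
For small $\alpha$ the product formula forces $z\bar z=1$, so that $z=\lambda(t)^{-1}$ with $t\in T(F)$.
By Lemma \ref{torus} (i) and (ii) we get $H_\fc(th)\leq|\fc|^{O(\alpha)}$.
\end{proof}

\subsection{Mixing of toric orbits}
For $u\in T(\A)$ we set
$$I_\fc(u)=\int_{[T]}\phi(yua_\fc)\overline{\phi(ya_\fc)}\,dy\quad\text{and}\quad m_\fc(u)=\langle ua_\fc\phi,a_\fc\phi\rangle.$$
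By \eqref{torusheight} and \eqref{gap} we have $m_\fc(u)\ll H_\fc(u)^{-1/5}$.

\begin{Theorem}[Mixing]\label{mixing}
There is an absolute constant $0<\delta_0<1/100$ such that
$$I_\fc(u)=\sum_{\substack{t\in T(F)\\ H(tu)\leq X}}m_\fc(tu)+O(X^{-1/5})$$
for all $\delta_0$-smooth moduli $\fc$, all $u\in T(\A)$ and all $1\leq X\leq|\fc|^{\delta_0}$.
\end{Theorem}

\begin{proof}
By \eqref{count} the sum has $\ll X^6$ terms.
In particular, we may assume that $|\fc|$ is large.
Fix a small absolute constant $\alpha>0$, and call $u$ \emph{small} if $H_\fc(u)\leq|\fc|^\alpha$.
By Lemma \ref{torus} (i) at most one element of $T(F)u$ is small.
The remaining terms contribute $\ll X^6|\fc|^{-\alpha/5}$, which is $\ll X^{-1/5}$ if $\delta_0$ is small enough.

Suppose that no element of $T(F)u$ is small.
Lemma \ref{torus} (iii) shows that $I_\fc(u)=\int_{[T]}\Psi_\fc(yu,y)\,dy$.
By Lemma \ref{reduction} (i) we may assume $u=u_1h$ and $y=y_1k$, where $u_1,y_1\in T(\A^S)$ have bounded height and $h,k\in K\cap T_S$.
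Then $\Psi_\fc(yu,y)=\Psi_\fc(y_1u_1h,y_1)$.
By Proposition \ref{closing}, applied with $\alpha/2$, the class of $h$ does not lie in $\EE_\fc(|\fc|^{\delta_0})$.
Hence $|I_\fc(u)|\leq|\fc|^{-\delta_0}$, as required.

Otherwise we may assume that $u$ itself is small.
Put $g=a_\fc^{-1}ua_\fc$ and $K'=\prod_{\p\in S}K_\p(s+r_\p)$, where $H_\p(g)=q^{r_\p}$.
This group fixes $g\phi$, and Lemma \ref{torus} (iii) gives
$$I_\fc(u)=\int_{[T]}\int_{K'}\phi(yka_\fc g)\overline{\phi(yka_\fc)}\,dk\,dy.$$
We apply Lemma \ref{equi}.
Since $\eta\notin\mathcal{X}$, the only element of $\mathcal{X}$ that is trivial on $[T]$ is $\mu=1$.
Therefore $I_\fc(u)=m_\fc(u)+O(|\fc|^{-1/6})$.
Finally, if $m_\fc(u)$ does not occur in the sum, then $H(u)>X$ and $m_\fc(u)\ll X^{-1/5}$.
\end{proof}

\section{Central values}
We now average toric periods over groups of characters of finite order and evaluate the average by Theorem \ref{mixing}.
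We put $\epsilon_0=\delta_0/20$.

For a unitary character $\chi$ of $[T]$ let $P(\phi,\chi)=\int_{[T]}\phi(t)\chi(t)\,dt$.
We use the following results of Tunnell, Saito and Waldspurger (see \cite{Tu}, \cite{Sa} and \cite{Wa}).
Let $\Sigma(\chi)$ be the set of places $v$ with $\Hom_{T_v}(\pi_v\otimes\chi_v,\C)=0$.
\begin{itemize}
\item If $v\in\Sigma(\chi)$, then $v$ is non-split in $E$ and $\pi_v$ is square-integrable. A prime at which $\chi$ is sufficiently ramified does not lie in $\Sigma(\chi)$.
\item The root number of $\pi_E\otimes\chi$ is $(-1)^{\#\Sigma(\chi)}$.
\item The space $\Hom_{T_v}(\pi_{B,v}\otimes\chi_v,\C)$ is non-zero for all $v$ if and only if $B$ is ramified exactly at $\Sigma(\chi)$. In this case $P(\cdot,\chi)$ is non-zero on $\pi_B$ if and only if $L(1/2,\pi_E\otimes\chi)\neq0$.
\end{itemize}

\subsection{Averages of toric periods}\label{Averages}
Let $B$ and $S$ be as before.
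Fix a unitary character $\chi_0$ of $[T]$ such that
\begin{align}\label{local}
\Hom_{T_v}(\pi_{B,v}\otimes\chi_{0,v},\C)\neq0\quad\text{for all }v\notin S.
\end{align}
Let $T_\p^1$ be the maximal compact subgroup of $T_\p$, and put
$$C=T_\infty\prod_{\p\notin S}T_\p^1,\qquad U(\m)=\prod_{\p\in S}U_\p^{(\ord_\p\m)}.$$
Let $\FF$ be a group of finite order characters of $[T]$ that are trivial on $C$.
Those that are also trivial on $U(\m)$ form a finite group $\FF(\m)$.
The quantity
$$R(\m)=[U(\OO_F):U(\m)]\big/\#\FF(\m)$$
measures how thin this family is.
Suppose that we are given moduli $\m_1\mid\m_2\mid\ldots$ with
\begin{align}\label{chain}
|\m_n|\to\infty,\qquad|\m_{n+1}|\ll|\m_n|^2,\qquad R(\m_n)\ll|\m_n|^{\epsilon_0}.
\end{align}
Let $Z_n\subseteq T(\A)$ be the common kernel of the characters in $\FF(\m_n)$, and put $D_n=Z_n\cap T(\A^S)$.
We represent the elements of $D_n/C$ by adeles $w$ supported at split primes.
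Then $H(w)$ only depends on $wC$, and it is the minimum of $H$ on this coset.

\begin{Lemma}\label{divisors}
For $X\leq|\m_n|^{1/2}$ the number of $w\in D_n/C$ with $H(w)\leq X$ is $\ll X^{1/10}$, uniformly in $n$.
\end{Lemma}

\begin{proof}
We may assume that $X$ is large.
Let $l\leq n$ be minimal with $|\m_l|\geq X^2$, so that $|\m_l|\ll X^4$.
Fix a compact neighbourhood $\Omega$ of $1$ in $C$.
The union of the disjoint sets $w\Omega U(\m_l)$ injects into $[T]$.
For otherwise there would be $1\neq t\in T(F)$ with $t\equiv1\bmod\m_l$ and $H(t)\ll X^2$, contrary to Lemma \ref{torus} (i).
Each of these sets has measure $\asymp[U(\OO_F):U(\m_l)]^{-1}$.
They all map to $T(F)\backslash Z_l$, which has measure $1/\#\FF(\m_l)$.
So their number is $\ll R(\m_l)\ll X^{4\epsilon_0}$.
\end{proof}

\begin{Lemma}\label{mainterm}
There is a unit vector $\phi^S=\otimes_{v\notin S}\phi_v$, finite under $\prod_{v\notin S}K_v(0)$, whose matrix coefficient $m^S(u)=\langle u\phi^S,\phi^S\rangle$ satisfies
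$$\Bigl|\int_{u\in D_n,\ H(u)\leq X}m^S(u)\,\chi_0\chi(u)\,du\Bigr|\gg1$$
uniformly in $n$, in $\chi\in\FF$ and in all large $X\leq|\m_n|^{1/2}$.
\end{Lemma}

\begin{proof}
At a non-split place $v$ we use \eqref{local} to choose $\phi_v$ such that $T_v$ acts on it by $\chi_0^{-1}$.
At almost all of them we take the spherical vector.
At a split place we use the Kirillov model, a space of square-integrable functions on $T_v$.
If $v$ is Archimedean and split, the integral of $\langle u\phi_v,\phi_v\rangle\chi_0(u)$ over $T_v$ is the squared absolute value of a local zeta integral at $1/2$.
We choose $\phi_v$ such that it is non-zero.
Thus
$$M=\int_{T_\infty}\langle u\phi_\infty,\phi_\infty\rangle\chi_0(u)\,du\neq0,$$
and the integral converges absolutely by \eqref{gap}.

Let $N$ exceed the norms of all primes at which $\pi$ or $\chi_0$ is ramified.
At a split prime $\p\notin S$ with $|\p|\leq N$ let $\phi_\p$ be supported on $T_\p^1$ and proportional to $\chi_0^{-1}$ there.
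Its matrix coefficient vanishes on $T_\p\setminus T_\p^1$.
At the other split primes we take the spherical vector.

Give $\prod_{\p\notin S}T_\p^1$ volume one.
The contribution of $C$ to the integral tends to $M$ as $X\to\infty$.
Another coset $wC$ contributes nothing unless it is supported at primes of norm greater than $N$.
In that case $H(w)>N$, and by \eqref{gap} the contribution is $\ll H(w)^{-1/5}$ with a constant independent of $N$.
By Lemma \ref{divisors} these contributions add up to $O(N^{-1/10})$, again with a constant independent of $N$.
We choose $N$ such that this is less than $|M|/2$.
\end{proof}

From now on let $\phi=\phi^S\otimes\bigotimes_{\p\in S}\phi_\p$, where $\phi_\p$ is a new vector of norm one for $\p\in S$.
We will always arrange that $K$ fixes $\phi$.
Given $\chi_1\in\FF$ and a modulus $\fc$, orthogonality of characters yields
$$\PP_n(\fc):=\sum_{\chi\in\chi_1\FF(\m_n)}|P(a_\fc\phi,\chi_0\chi)|^2=\#\FF(\m_n)\int_{T(F)\backslash Z_n}I_\fc(u)\,\chi_0\chi_1(u)\,du.$$
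If $\fc$ is $\delta_0$-smooth and $X\leq|\fc|^{\delta_0}$, we insert Theorem \ref{mixing} and unfold the sum:
\begin{align}\label{average}
\PP_n(\fc)=\#\FF(\m_n)\int_{u\in Z_n,\ H(u)\leq X}m_\fc(u)\,\chi_0\chi_1(u)\,du+O(X^{-1/5}).
\end{align}
For arbitrary $\fc$ and $X$ the same formula holds trivially with the error term $O(X^6)$.
In both applications we will reduce the domain of integration to $U(\m_n)\times D_n$.
Since $\#\FF(\m_n)\vol U(\m_n)\asymp1/R(\m_n)$, Lemma \ref{mainterm} then bounds the main term from below.

\subsection{Ring class characters}
The next lemma supplies moduli modulo which there are few units.

\begin{Lemma}\label{sieve}
There is a set $S=\{\p_1,\p_2,\ldots\}$ of inert primes, avoiding any given finite set, with the following property.
Let $\m_n=\p_1\cdots\p_n$, and let $\FF$ be the group of all finite order characters of $[T]$ trivial on $C$.
Then $|\p_n|\ll\log|\m_n|$ and $R(\m_n)\leq|\m_n|^{o(1)}$.
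\end{Lemma}

\begin{proof}
Let $0<\theta<1/2$.
Let $S$ consist of the inert primes outside the given set whose norm $q$ is a prime number such that $q+1$ has no prime factor exceeding $q^{1-\theta}$.
There are $(1/2+o(1))x/\log x$ inert primes of degree one and norm at most $x$.
If $q+1=a\ell$ with a prime $\ell>q^{1-\theta}$, then $a\leq2x^\theta$.
By the upper bound sieve for pairs of primes (cf.~\cite{HR}, Chapter 2) the number of such $q\leq x$ is at most an absolute constant times
$$\sum_{a\leq2x^\theta}\frac{x}{\varphi(a)\log^2x}\leq(2\theta+o(1))\frac{x}{\log x}.$$
Each $q$ is the norm of at most $[F:\Q]$ primes.
So for small $\theta$ the set $S$ contains $\gg x/\log x$ primes of norm at most $x$, for all large $x$.

Order $S$ by norm and put $x=|\p_n|$.
Then $\log|\m_n|\gg x$.
The group $U(\OO_F)/U(\m_n)$ is a product of cyclic groups of orders $|\p_i|+1$.
Its exponent is therefore at most $(x+1)^{x^{1-\theta}}=|\m_n|^{o(1)}$.
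Now $R(\m_n)$ is at most the order of the image of $T(F)\cap CU(\OO_F)$ in this group, and $T(F)\cap CU(\OO_F)$ is finitely generated by the unit theorem.
\end{proof}

\begin{Theorem}[Ring class twists]\label{horizontal}
Let $E/F$ be a quadratic extension of number fields and $\pi$ a cuspidal automorphic representation of $\PGL_2(\A)$ with $\pi\not\cong\pi\otimes\eta$.
Let $\chi_0$ be a unitary character of $[T]$ such that $\pi_E\otimes\chi_0$ has root number $+1$.
Then there are infinitely many characters $\chi$ of $[T]$ of finite order with
$$L(1/2,\pi_E\otimes\chi_0\chi)\neq0.$$
They can be chosen trivial on $T_\infty$ and on $T_\p^1$ for all $\p$ in a given finite set.
\end{Theorem}

\begin{proof}
Let $B$ be the quaternion algebra ramified at $\Sigma(\chi_0)$, so that \eqref{local} holds.
Take $S$, $\FF$ and $\m_n$ from Lemma \ref{sieve}, with all primes of $S$ of large norm.
Then we are in case (H), condition \eqref{chain} is satisfied, and $\pi$ and $\chi_0$ are unramified at $S$.
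We take $\chi_1=1$.

For $\p\in S$ put $\omega_\p=\langle a_{\p^2}\phi_\p,\phi_\p\rangle$, and for a modulus $\fe$ put $c(\fe)=\prod_{\p\mid\fe}(-\omega_\p)$.
By \eqref{gap} we have $c(\fe)\ll|\fe|^{-2/5}$, and we may assume $|\omega_\p|\leq1/2$.
If $\p\nmid\fc$, the factor of $m_\fc$ at $\p\in S$ is the constant function $1$ on $T_\p$.
If $\p\mid\fc$, then by \eqref{torusheight} it equals $1$ on $U_\p^{(1)}$ and $\omega_\p$ elsewhere.
With $\m=\m_n$ it follows that
$$\sum_{\fe\mid\m}c(\fe)\,m_{\m/\fe}=\prod_{\p\mid\m}(1-\omega_\p)\cdot\mathbf{1}_{U(\m)}\otimes m^S.$$

We form the same linear combination of the formulas \eqref{average}, with $X=|\m|^{\delta_0/2}$.
For large $n$ the error term $O(X^{-1/5})$ is available whenever $|\fe|\leq|\m|^{1/2}$.
For the other $\fe$ we have $c(\fe)X^6\ll X^{-1/5}$.
The number of divisors of $\m$ is $|\m|^{o(1)}$, and $\prod_{\p\mid\m}|1-\omega_\p|\geq|\m|^{-o(1)}$.
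By Lemmas \ref{mainterm} and \ref{sieve} we conclude that
\begin{align}\label{lower}
\Bigl|\sum_{\fe\mid\m}c(\fe)\,\PP_n(\m/\fe)\Bigr|\geq|\m|^{-o(1)}.
\end{align}

Suppose that $P(\cdot,\chi_0\chi)$ is non-zero for only finitely many $\chi\in\FF$.
These characters are trivial on $T_\p$ for almost all $\p\in S$.
By Lemma \ref{torus} (iii) the mean of $a_\p\phi_\p$ under $T_\p$ is $\langle a_\p\phi_\p,\phi_\p\rangle\phi_\p$.
So \eqref{gap} gives $\PP_n(\fc)\ll|\fc|^{-2/5}$ for all $\fc$.
The left hand side of \eqref{lower} is then at most $|\m|^{-2/5+o(1)}$, a contradiction.
\end{proof}

\subsection{Anticyclotomic towers}
In the vertical case the following local computation takes the place of the sum over divisors.

\begin{Lemma}\label{primitive}
Let $\p\in S$.
There is a constant $c_\p\neq0$ with the following property.
Let $n$ be large and let $\chi$ be a character of $T_\p$ of conductor $\p^n$.
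Then the mean of $u\mapsto\langle ua_{\p^n}\phi_\p,a_{\p^n}\phi_\p\rangle\chi(u)$ is $c_\p$ on $U_\p^{(n-1)}$ and zero on every other coset of $U_\p^{(n-1)}$.
\end{Lemma}

\begin{proof}
Let $\p^f$ be the conductor of $\pi_\p$, let $w_0$ be the base vertex of the tree, and put $w_j=a_{\p^j}w_0$.
The vector $a_{\p^n}\phi_\p$ is fixed by the stabilizer of the path $W=(w_{n-f},\ldots,w_n)$.
So the matrix coefficient only depends on the $G_\p$-orbit of the pair $(W,uW)$.

By \eqref{torusheight} there are two possibilities.
Either $W$ and $uW$ start at the same vertex, or they are the two end segments of the geodesic from $w_n$ to $uw_n$.
The group $G_\p$ acts transitively on triples of vertices with given mutual distances.
Hence the orbit of $(W,uW)$ only depends on the distance from $w_n$ to $uw_n$, i.e.~on $H_{\p^n}(u)$.

Thus the matrix coefficient is constant on every non-trivial coset of $U_\p^{(n-1)}$.
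It is $1$ on $U_\p^{(n)}$, and on the rest of $U_\p^{(n-1)}$ it equals
$$\omega=\left\langle\left(\begin{smallmatrix}1&\varpi^{-1}\\0&1\end{smallmatrix}\right)\phi_\p,\phi_\p\right\rangle.$$
We have $\omega\neq1$, because the Kirillov function of a new vector, taken with respect to an unramified additive character, does not vanish on the units.
The claim follows with $c_\p=(1-\omega)/q$.
\end{proof}

Let $p$ be a prime number and $\Gamma\cong\Z_p^\rho$ a quotient of $[T]$ with $\rho\geq1$.
Let $S$ be the set of primes $\p$ such that $T_\p^1$ has non-trivial image in $\Gamma$.
They lie above $p$, and we put $d_S=\sum_{\p\in S}[F_\p:\Q_p]$.
Since $\Gamma$ is torsion-free, its characters are trivial on $C$.
Therefore $\Sigma(\chi_0\chi)=\Sigma(\chi_0)\setminus S$ for all characters $\chi$ of $\Gamma$ that are sufficiently ramified at every $\p\in S$.
We call the common root number of these twists the \emph{generic root number}.

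\begin{Theorem}[Anticyclotomic towers]\label{vertical}
Let $E/F$ and $\pi$ be as in Theorem \ref{horizontal}, and let $\chi_0$ be a unitary character of $[T]$.
Suppose that $\rho\geq(1-\epsilon_0)d_S$ and that the generic root number is $+1$.
Then there are characters $\chi$ of $\Gamma$ of finite order, arbitrarily highly ramified at all $\p\in S$, with
$$L(1/2,\pi_E\otimes\chi_0\chi)\neq0.$$
If $d\leq\epsilon_0[F:\Q]$, the condition on $\rho$ holds for the maximal torsion-free pro-$p$ quotient $\Gamma$ of $[T]$, for every $p$.
\end{Theorem}

\begin{proof}
The maximal quotient has rank at least $[F:\Q]-d$, and $d_S\leq[F:\Q]$.
This proves the last statement.

Let $B$ be ramified at $\Sigma(\chi_0)\setminus S$.
We work in case (V), with $s$ so large that $K$ fixes the new vectors.
Let $\FF$ be the group of finite order characters of $\Gamma$.
Choose a continuous homomorphism $l\colon\Gamma\to\Z_p$ that is non-zero on $T_\p^1$ for all $\p\in S$, and put $\psi_n=\exp(2\pi i\,l/p^n)$.
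For large $n$ let $\fc_n$ be the $S$-part of the conductor of $\chi_0\psi_n$, and put $\m_n=\fc_n\prod_{\p\in S}\p^{-1}$.

For large $j$ the $p$-th power map sends $U_\p^{(j)}$ onto $U_\p^{(j+\ord_\p p)}$.
Hence $\ord_\p\fc_n-n\ord_\p p$ is eventually constant, and $|\m_n|\asymp p^{nd_S}$.
For the same reason there is $n_0$ such that $\FF(\m_n)$ contains all characters of $\Gamma$ of order dividing $p^{n-n_0}$.
So $R(\m_n)\ll p^{n(d_S-\rho)}$, and \eqref{chain} holds.

We apply \eqref{average} with $\chi_1=\psi_n$, $\fc=\fc_n$ and $X=|\m_n|^{\delta_0}$.
Note that $\fc_n$ is $\delta_0$-smooth for large $n$.
The domain of integration is a union of cosets of $U(\m_n)$.
By Lemma \ref{primitive} only those in $U(\m_n)\times D_n$ contribute, and by Lemma \ref{mainterm} the main term has absolute value $\gg1/R(\m_n)\gg|\m_n|^{-\delta_0/20}$.
The error term is $O(|\m_n|^{-\delta_0/5})$.
Thus for every large $n$ there is $\chi\in\psi_n\FF(\m_n)$ with $P(a_{\fc_n}\phi,\chi_0\chi)\neq0$.
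This character has conductor $\fc_n$.
\end{proof}

\section{Hilbert modular forms}\label{Applications}
We close by translating the theorems into statements about cohomology.
Let $F$ be totally real and $d\geq1$.
Suppose that $B$ is split at exactly those real places that split in $E$.
All representations $\pi$ in this section have parallel weight $2$.
They satisfy $\pi\not\cong\pi\otimes\eta$, since a representation induced from $E$ is a principal series at every split real place.

\subsection{Toric cycles}
Let $K_\infty^+$ be the identity component of $\prod_{v\mid\infty}K_v(0)$, and let $U$ be a neat compact open subgroup of $G(\A^\infty)$.
The Shimura variety $X_U=[G]/K_\infty^+U$ has complex dimension $d$.
For $g\in G(\A^\infty)$ the map $t\mapsto tg$ sends
$$[T]\big/\bigl(T(\A)\cap K_\infty^+gUg^{-1}\bigr)$$
to $X_U$.
The connected components of this space are compact tori of dimension $d$.
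We call their classes in $\mathrm{H}_d(X_U,\Z)$ the \emph{toric cycles} of $E$.

\begin{Theorem}[Toric cycles]\label{cycles}
A cuspidal class in $\mathrm{H}^d(X_U,\C)$ that vanishes on all toric cycles of $E$ is zero.
\end{Theorem}

\begin{proof}
In the limit over $U$ the cuspidal cohomology is a representation of $G(\A^\infty)\times\pi_0(T_\infty)$.
It is the multiplicity free sum of the $\pi_B^\infty\otimes\epsilon$, where $\pi$ has parallel weight $2$ and $\epsilon$ runs over the characters of $\pi_0(T_\infty)$.
The classes that vanish on all toric cycles form a subrepresentation.
We have to show that it contains none of the summands.

Fix $\pi$ and $\epsilon$.
Let $\Sigma$ be the finite set of non-split primes at which $\pi$ is square-integrable.
For $\p\in\Sigma$ choose a character $\chi_\p$ of $T_\p$ with $\Hom_{T_\p}(\pi_{B,\p}\otimes\chi_\p,\C)\neq0$.
By Chevalley's theorem \cite{Ch} the character $\epsilon\prod_{\p\in\Sigma}\chi_\p$ is trivial on a congruence subgroup of the relative units of level prime to $\Sigma$.
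It therefore extends to a character $\chi_0$ of $[T]$ of finite order, and $B$ is ramified exactly at $\Sigma(\chi_0)$.

By Theorem \ref{horizontal} we may change $\chi_0$, keeping its components at $\Sigma$ and at infinity, so that $P(\cdot,\chi_0)\neq0$ on $\pi_B$.
This functional is a product of local ones.
Its factor at a split real place is a zeta integral, which on the cohomological vector $\phi_\infty^\epsilon$ of sign $\epsilon$ is a non-zero Gamma factor.
Hence $P(\phi_\infty^\epsilon\otimes\phi^\infty,\chi_0)\neq0$ for some $\phi^\infty\in\pi_B^\infty$.
Since $\chi_0$ is locally constant, this period is a finite linear combination of the integrals of the associated differential form over toric cycles.
\end{proof}

\subsection{Stickelberger elements and $p$-adic $L$-functions}
As in \cite{BG} we now assume that $B$ is non-split and that $\pi$ is special at the primes ramified in $B$.
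Call a finite order character $\chi$ of $[T]$ \emph{admissible} if $B$ is ramified exactly at $\Sigma(\chi)$ and its conductor $\m$ is allowable in the sense of \cite{BG}, Section 2.3.
Let $\Theta_\chi$ be the Stickelberger element $\Theta_\m(L/F,\pi_B)^{\chi_\infty}$ of \cite{BG}, Section 3.1, where $L/E$ is the extension cut out by $\chi$.
For admissible $\chi$ the interpolation formula of \cite{BG}, Section 3.2, shows that
\begin{align}\label{interpolation}
\chi(\Theta_\chi)\neq0\quad\Longleftrightarrow\quad L(1/2,\pi_E\otimes\chi)\neq0.
\end{align}

Let $p$ be a prime number such that $\pi$ is unramified and ordinary at all $\p\mid p$, with unit roots $\alpha_\p$.
Let $\Gamma\cong\Z_p^\rho$ be the maximal torsion-free pro-$p$ quotient of $[T]$.
If $\chi_0$ is admissible, then so is $\chi_0\chi$ for every finite order character $\chi$ of $\Gamma$.
The norm relations of \cite{BG}, Section 3.1, and the usual regularization by unit roots (cf.~\cite{BD}, Section 2) produce a $p$-adic $L$-function $L_p(\pi,\chi_0)\in\OO[[\Gamma]]$, where $\OO$ is a finite extension of $\Z_p$.
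Its value at $\chi$ is $\chi_0\chi(\Theta_{\chi_0\chi})$ up to a unit and up to factors $1-\zeta\alpha_\p^{-1}$ with roots of unity $\zeta$.
These factors are non-zero, as $\alpha_\p$ has complex absolute value greater than one.

\begin{Corollary}\label{padic}
Let $\chi_0$ be an admissible character.
\begin{enumerate}[(i)]
\item There are infinitely many finite order characters $\chi$, unramified at $p$, such that $\chi_0\chi$ is admissible and both $\Theta_{\chi_0\chi}$ and $L_p(\pi,\chi_0\chi)$ are non-zero.
The statement on $\Theta_{\chi_0\chi}$ needs no hypothesis on $p$.
\item If $d\leq\epsilon_0[F:\Q]$, then $L_p(\pi,\chi_0)\neq0$.
Moreover, $L(1/2,\pi_E\otimes\chi_0\chi)$ vanishes for only $O(p^{n(\rho-1)})$ of the $p^{n\rho}$ characters $\chi$ of $\Gamma$ of order dividing $p^n$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Admissible characters have root number $+1$.
For (i) we apply Theorem \ref{horizontal} with characters that are trivial on $T_\p^1$ at all primes dividing $p$ or the conductor of $\pi$.
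Twisting by them preserves admissibility.
By \eqref{interpolation} the element $\Theta_{\chi_0\chi}$ is non-zero, and so is the value of $L_p(\pi,\chi_0\chi)$ at the trivial character.

The first claim of (ii) follows in the same way from Theorem \ref{vertical}.
The second follows because a non-zero element of $\OO[[\Gamma]]$ vanishes at $O(p^{n(\rho-1)})$ characters of order dividing $p^n$ (cf.~\cite{Mo}).
\end{proof}

\end{document}
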